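\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{mainquest}{Question}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
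\newcommand{\cEnd}{\mathcal{E}nd}
\newcommand{\cHom}{\mathcal{H}om}
\newcommand{\D}{\mathrm{D}^b}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\dep}{dep}

\title{On the existence of stable vector bundles on $K3^{[n]}$-type IHS manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an existence theorem for slope-stable modular vector bundles whose Chern character is prescribed up to a multiple, on every irreducible holomorphic symplectic manifold of $K3^{[n]}$-type. The Chern characters of the stable bundles that deform with the manifold span an algebra containing the Chern classes and the Beauville--Bogomolov--Fujiki class. We show that the classes $\ch(E)/\rk(E)$ include all rational points of an unbounded open subset of the affine space they span. In particular, every large rational number is a normalised discriminant. For fourfolds we give an explicit region.
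\end{abstract}

\maketitle
{\hypersetup{linkcolor=black}\setcounter{tocdepth}{1}\tableofcontents}

\section*{Introduction}

On a projective $K3$ surface one knows which classes are Chern characters of stable sheaves \cite{Muk87,Yos01}, and on any projective surface stable bundles exist once the second Chern class is large \cite{Mar78,Tau84}. This paper proves a theorem of the second kind for modular bundles on irreducible holomorphic symplectic (IHS) manifolds of $K3^{[n]}$-type.

Let $Y$ be such a manifold, projective or not, with $n\geq 2$. Let $\sH(Y)\subset H^*(Y,\QQ)$ be the algebra of classes that remain of Hodge type on every deformation of $Y$. It contains the class $q_Y^\vee\in H^4(Y,\QQ)$ dual to the Beauville--Bogomolov--Fujiki form $q_Y$. Call a K\"ahler class \emph{generic} if it is orthogonal to no non-zero class of $\NS(Y)$. Call a vector bundle $E$ \emph{admissible} if $c_1(E)=0$, $c_2(E)\in\sH(Y)$, and $E$ is slope stable for a generic K\"ahler class. Admissible bundles are modular and hyperholomorphic, and they deform to every deformation of $Y$. Let $\sR(Y)\subset\sH(Y)$ be the $\QQ$-span of their Chern characters, and let $\sR^+(Y)\subset \sR(Y)$ consist of the classes without constant term. Fix a norm on $\sR^+(Y)_\RR$.

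\begin{mainthm}\label{thm_main}
Let $Y$ be an IHS manifold of $K3^{[n]}$-type, $n\geq 2$, and let $\omega$ be a generic K\"ahler class.
\begin{enumerate}[label=\normalfont(\arabic*)]
\item $\sR(Y)$ is a graded subalgebra of $\sH(Y)$. It contains $q_Y^\vee$ and all the Chern classes of $Y$.
\item There is a non-empty open convex cone $\cC\subset\sR^+(Y)_\RR$, whose closure contains $-\log\td_Y$, with the following property. For every closed cone $\cC'\subset\cC\cup\{0\}$ there is $\epsilon>0$ such that, for every rational class $x\in\cC'$ with $\|x\|\geq 1/\epsilon$, there is an $\omega$-slope stable modular vector bundle $E$ on $Y$ with
\[
\ch(E)=\rk(E)\exp(x).
\]
\item One can choose $E$ so that the moduli space of stable bundles has dimension at least $\epsilon\|x\|$ at $[E]$. If $Y$ is projective, then $E$ is slope stable for some polarisation.
\end{enumerate}
\end{mainthm}

The bundles in Theorem~\ref{thm_main} are untwisted, and no bound is placed on the denominator of $x$. The rank is not prescribed: it necessarily grows with that denominator, and we do not control it.

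The theory of hyperholomorphic bundles is due to Verbitsky \cite{Ver96a}. O'Grady \cite{OG22} called a torsion-free sheaf $F$ \emph{modular} if its discriminant $\Delta(F)=c_1(F)^2-2\rk(F)\ch_2(F)$ satisfies
\[
\int_Y\Delta(F)\,\lambda^{2n-2}=d(F)\,(2n-3)!!\,q_Y(\lambda)^{n-1}\qquad\text{for all }\lambda\in H^2(Y,\CC),
\]
for some $d(F)\in\QQ$. Stable modular bundles have been obtained in three main ways. O'Grady \cite{OG22,OG24,OG26} and Markman \cite{Mar24a,Mar24b} induced them from $K3$ surfaces. Bottini \cite{Bot24}, following Markman, transformed sheaves supported on Lagrangian surfaces. Fatighenti, Onorati, Frassineti and Tufo \cite{Fat23,FO24,FT25} applied Schur functors to rigid bundles. Our starting point is the paper of Bignami, Buelli, Mac\'ias Tarr\'io, Vacca and Zuliani \cite{BBMVZ}. They show that the fibres of Markman's Fourier--Mukai kernels, which have $\Delta/\rk^2=c_2(Y)/12$, fill components of moduli spaces that are again of $K3^{[n]}$-type.

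Each of these constructions yields particular Chern characters. In \cite[Section 1.2]{OG26}, O'Grady lists the basic open problems of the theory, and the first is to decide when a stable bundle with assigned characteristic classes exists. The usual way of increasing $c_2$, modification in codimension two, is not available here, because a very general deformation of $Y$ has no proper subvarieties of positive dimension. Theorem~\ref{thm_main} gives an asymptotic answer, up to scaling, in every dimension. To our knowledge, it was not known before that the classes $\ch(E)/\rk(E)$ are dense in any open set, even for $n=2$.

\subsection*{Idea of proof}
We work on a very general $Y$ and let the fibres $\U_x$ of Markman's kernels play the role of the line bundles of degree zero on an abelian variety. The first step is a vanishing theorem: after tensoring with enough general $\U_x$, a hyperholomorphic bundle has cohomology only in degree $n$. As in the work of Kr\"amer and Weissauer \cite{KW15}, the vanishing comes from a hard Lefschetz theorem, although the argument is different. The second step shows that general tensor products and Fourier--Mukai transforms remain stable.

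The classes $\log(\ch(E)/\rk(E))$ therefore contain an additive semigroup preserved by certain birational maps $f_r$, one for each kernel of rank $n!r^n$. These maps behave like $x\mapsto 1+1/(r^2x)$. Combining them for varying $r$, we reach every class of denominator $M$ lying at depth of order $\log M$ in a cone. Finally, a procedure modelled on continued fractions replaces a class by a deeper one. The depth grows much faster than the logarithm of the denominator, so the procedure terminates.

\subsection*{Corollaries and open questions}
The first consequence holds in every dimension.

\begin{maincor}\label{cor_disc}
Let $Y$ be an IHS manifold of $K3^{[n]}$-type, $n\geq2$.
\begin{enumerate}[label=\normalfont(\arabic*)]
\item There is a class $\theta\in1+\sR^+(Y)$ such that, for every $\gamma\in1+\sR^+(Y)$ and every large enough $t\in\QQ$, a multiple of $\gamma\theta^t$ is the Chern character of an admissible bundle.
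\item Every large enough rational number equals $d(E)/\rk(E)^2$ for an admissible bundle $E$.
\end{enumerate}
\end{maincor}

For fourfolds, $\sR(Y)=\sH(Y)$ has basis $1,c_2(Y),c_2(Y)^2$, and we obtain an explicit region. The statement applies, for instance, to the Fano variety of lines of every smooth cubic fourfold.

\begin{maincor}\label{cor_fourfolds}
Let $\tau$ be a rational number with $\frac{20}{69}<\tau<\frac{25}{46}$. For every large enough $a\in\QQ$, every IHS manifold $Y$ of $K3^{[2]}$-type carries an admissible bundle $E$ with
\[
\ch(E)=\rk(E)\bigl(1-a\,c_2(Y)+\tau a^2\,c_2(Y)^2\bigr).
\]
\end{maincor}

We do not claim that this interval is optimal, and we do not determine the cone $\cC$. Two further problems remain.

\begin{mainquest}
Does $\sR(Y)$ contain every monodromy-invariant class?
\end{mainquest}

\begin{mainquest}
For a given class $x$ as in Theorem~\ref{thm_main}, which ranks occur?
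\end{mainquest}

\subsection*{Structure of the paper}
Section~\ref{sec_prelim} states the results of Verbitsky and Markman that we use. Section~\ref{sec_vanishing} proves the vanishing and stability theorems. Section~\ref{sec_semigroup} studies the resulting semigroup and proves part (1) of Theorem~\ref{thm_main}. Section~\ref{sec_existence} proves the remaining parts and Corollary~\ref{cor_disc}. Section~\ref{sec_examples} treats fourfolds. Appendix~\ref{app} contains two complements on Markman's kernels.

\subsection*{Notation}
All IHS manifolds are of $K3^{[n]}$-type, for a fixed $n\geq2$. A property holds at a \emph{general} point if it holds outside a proper analytic subset. Bundles are untwisted unless stated otherwise, and $\cEnd_0$ denotes traceless endomorphisms. For a twisted bundle $\cK$ on $Z\times Y$ we write $\cK_z=\cK|_{\{z\}\times Y}$ and $\cK^y=\cK|_{Z\times\{y\}}$. The class $\kappa(E)$ of a twisted bundle is the usual extension of $\ch(E)e^{-c_1(E)/\rk(E)}$ (see \cite[Definition 1.3]{Mar24a}). We put
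\[
\ell(E)=\log\bigl(\kappa(E)/\rk(E)\bigr),
\]
which is additive under tensor products; see \cite{DFO25} for these logarithmic characters. Finally, $\delta_t$ is the ring automorphism that multiplies $H^{2j}$ by $t^j$, and $\pt$ is the class of a point.

\section{Hyperholomorphic bundles on very general manifolds}\label{sec_prelim}

\subsection{Verbitsky's results}
The algebra $\sH(Y)$ consists of the classes killed by the subalgebra $\mathfrak{so}(H^2(Y))$ of the Looijenga--Lunts--Verbitsky (LLV) algebra. It vanishes in degree $2$, and $\int_Y(q_Y^\vee)^n\neq0$ (see \cite{Ver96b}).

We call $Y$ \emph{very general} if all its Hodge classes lie in $\sH(Y)$ and it has no proper subvariety of positive dimension. By \cite{Ver98}, this holds outside countably many proper analytic subsets of the period domain.

Let $Y$ be very general. Then $\Pic(Y)=0$, so a bundle is stable exactly when it has no subsheaf of intermediate rank. This condition does not depend on the K\"ahler class. For every hyperk\"ahler metric, the Hermite--Einstein connection of a polystable bundle is \emph{hyperholomorphic}, that is, its curvature is $SU(2)$-invariant \cite{Ver96a}. Polystable bundles are closed under duals, tensor products and direct summands, and morphisms between them are parallel.

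We call a twisted bundle $E$ on $Y$ \emph{polystable} if $\cEnd(E)$ is polystable, and \emph{stable} if $E$ is moreover simple. For untwisted bundles these are the usual notions, by \cite[Corollary 3.8]{AB01}. Twisted polystable bundles are closed under duals and tensor products.

\begin{thm}[{\cite[Theorem 4.2A]{Ver96a}}]\label{thm_lefschetz}
Let $G$ be a polystable bundle on a very general $Y$, and let $\bar\sigma$ generate $H^2(Y,\cO_Y)$. Then $\bar\sigma^{\,n-i}\colon H^i(Y,G)\to H^{2n-i}(Y,G)$ is an isomorphism for $i\leq n$.
\end{thm}

The next statement is the hyperk\"ahler Nahm transform.

\begin{thm}[{\cite{BJ03}, \cite[Example 4.19]{Ver01}}]\label{thm_nahm}
Let $\mathcal V$ be a bundle with a unitary hyperholomorphic connection on a product $X\times Y$ of compact hyperk\"ahler manifolds. Suppose that $H^i(Y,\mathcal V_x)=0$ for all $x\in X$ and all $i\neq n$. Then the bundle $R^np_{X*}\mathcal V$ has a unitary hyperholomorphic connection. In particular, it is polystable.
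\end{thm}

The following standard lemma reduces our problem to very general manifolds.

\begin{lem}\label{lem_transport}
Let $Y$ be very general, let $\omega$ be a generic K\"ahler class on an IHS manifold $Y'$, and let $g\colon H^*(Y,\QQ)\to H^*(Y',\QQ)$ be a parallel transport operator. There is a bijection between stable bundles on $Y$ and $\omega$-stable bundles on $Y'$ with $c_1=0$ and $c_2\in\sH(Y')$. It acts as $g$ on Chern characters and preserves the local dimension of moduli spaces. If $Y'$ is very general, it comes from a tensor equivalence between the categories of polystable bundles.
\end{lem}
\begin{proof}
Since $\omega$ is generic, its twistor line contains a manifold with trivial Picard group. By \cite{Ver96b} (see also \cite[Section 5]{Mar24a}), we can join $Y$ to $Y'$ by a chain of twistor lines that ends with the line of $\omega$, has trivial Picard group at its nodes, and induces $g$ on $H^2$. The chain then induces $g$ on $H^*$, by \cite[Proposition 1.9]{Mar10}.

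At a node, a stable bundle with $c_2\in\sH$ is stable and hyperholomorphic for every K\"ahler class. Along each line, keep the hyperholomorphic connection fixed and rotate the complex structure. This operation is reversible and preserves tensor products and parallel morphisms. It also identifies the moduli spaces of stable bundles homeomorphically, since each is the moduli space of irreducible hyperholomorphic connections.
\end{proof}

\subsection{Markman's Fourier--Mukai kernels}
Let $r\geq2$, and let $S$ be a $K3$ surface with $\Pic(S)=\ZZ h$ and $h^2=2r$. The moduli space $M=M_S(r,h,1)$ is a $K3$ surface carrying a universal bundle. Through the Bridgeland--King--Reid equivalence, this bundle induces the kernel $\U^{[n]}$ of an equivalence between $\D(M^{[n]})$ and $\D(S^{[n]})$. Markman deforms $\U^{[n]}$ along diagonal twistor paths; see \cite[Section 1.3]{BBMVZ} for an account. We use the outcome in the following form.

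\begin{thm}[Markman]\label{thm_kernel}
For every $r\geq2$ there are very general manifolds $X,Y$, Brauer classes $\alpha$ on $X$ and $\beta$ on $Y$, and an $\alpha\boxtimes\beta$-twisted bundle $\U$ of rank $n!r^n$ on $X\times Y$, with the following properties.
\begin{enumerate}[label=\normalfont(\arabic*)]
\item $\cEnd(\U)$ has a unitary hyperholomorphic connection for a product hyperk\"ahler structure.
\item The correspondence $W_r\colon H^*(Y,\QQ)\to H^*(X,\QQ)$ with class $\kappa(\U)\sqrt{\td_{X\times Y}}$ maps $H^i(Y,\QQ)$ isomorphically onto $H^{4n-i}(X,\QQ)$.
\item All the bundles $\U_x$ and $\U^y$ are stable, and the functors $\Phi_\U\colon\D(Y,\beta^{-1})\to\D(X,\alpha)$ and $\Phi_{\U^\vee}\colon\D(Y,\beta)\to\D(X,\alpha^{-1})$ are fully faithful.
\item Identify $\sH(X)$ and $\sH(Y)$, for all $r$, with one algebra $\sH$ by suitable parallel transport operators. Then the automorphisms $w_r=\frac{1}{n!r^n}\,\delta_r\circ W_r$ of the vector space $\sH$ form a finite set.
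\end{enumerate}
\end{thm}

The existence of $\U$ and parts (1) and (2) are in \cite[Lemma 4.1 and Theorem 8.4]{Mar24a}. Parts (3) and (4) are deduced from \cite{KK23,Mar24a} in Appendix~\ref{app}.

Put $u=-\log\td\in\sH$. By (2), both $W_r$ and its transpose send $\pt$ to $n!r^n\in H^0$. Hence $w_r(\pt)=1$ and
\begin{equation}\label{eq_fibres}
\ell(\U_x)=\ell(\U_x^\vee)=\ell(\U^y)=\ell((\U^y)^\vee)=u/2 .
\end{equation}

\section{Vanishing and stability}\label{sec_vanishing}

In this section we fix $r$ and a triple $(X,Y,\U)$ as in Theorem~\ref{thm_kernel}. We write $\U^+=\U$ and $\U^-=\U^\vee$. The goal is Theorem~\ref{thm_transform}, which turns a stable bundle on $Y$ into a stable bundle on $X$.

\subsection{The vanishing theorem}
The loci where cohomology jumps are controlled by the scarcity of subvarieties in powers of $X$.

\begin{lem}\label{lem_subvarieties}
Let $m\geq1$, and let $J\subset X\times X^m$ be an irreducible subvariety that surjects onto $X^m$. After renumbering the factors of $X^m$, there are $z,x_1\in X$ with $\{z\}\times\{x_1\}\times X^{m-1}\subset J$.
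\end{lem}
\begin{proof}
We may assume $J\neq X\times X^m$. The general fibre of $J\to X^m$ is then a proper subvariety of $X$, so it is finite. Thus $J\to X^m$ is a connected finite \'etale cover outside a proper analytic subset of $X^m$. This subset has codimension at least two, because $\Pic(X^m)=0$, so its complement is simply connected. Therefore $J$ is the graph of a meromorphic map $\phi\colon X^m\dashrightarrow X$.

If $\phi$ is not dominant, it is constant and we are done. Otherwise, the pull-back $\phi^*\sigma$ of the symplectic form has generic rank $2n$. It extends to $X^m$, so it equals $\sum c_ip_i^*\sigma$, and exactly one $c_i$ is non-zero, say $c_1$. At a general point, $\ker d\phi=\ker\phi^*\sigma=\ker dp_1$. Hence $\phi$ depends only on the first coordinate.
\end{proof}

\begin{thm}\label{thm_vanishing}
Let $k\geq0$, and let $\mathcal G$ be a twisted bundle on $X^k\times Y$ such that $\mathcal G_z$ is polystable for every $z\in X^k$. Let $m\geq2n+k$, and let $\varepsilon_1,\dots,\varepsilon_m$ be signs such that the bundles
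\[
\mathcal G_z(\underline x)=\mathcal G_z\otimes\U_{x_1}^{\varepsilon_1}\otimes\dots\otimes\U_{x_m}^{\varepsilon_m}
\]
are untwisted. Then, for general $\underline x\in X^m$, we have $H^i(Y,\mathcal G_z(\underline x))=0$ for all $z\in X^k$ and all $i\neq n$.
\end{thm}
\begin{proof}
For $0\leq a\leq n$, let $P(a,k)$ be the following statement: for all such data with $m\geq 2a+k$, and for general $\underline x$, we have $H^i(Y,\mathcal G_z(\underline x))=0$ for all $z$ and all $i<a$. By Theorem~\ref{thm_lefschetz}, the vanishing then also holds for $i>2n-a$. The statement $P(0,k)$ is trivial, and we need $P(n,k)$. It suffices to prove two implications.

\smallskip
\emph{$P(a,k)$ implies $P(a,k+1)$.} The points $(z,z',\underline x)\in X\times X^k\times X^m$ at which some $H^i$ with $i<a$ is non-zero form an analytic set. Suppose that this set surjects onto $X^m$. Then some component $J$ of its image in $X\times X^m$ does so too. By Lemma~\ref{lem_subvarieties}, we may assume that $J$ contains $\{z\}\times\{x_1\}\times X^{m-1}$. This contradicts $P(a,k)$ for the family $\mathcal G|_{\{z\}\times X^k\times Y}\otimes\U_{x_1}^{\varepsilon_1}$ and the remaining $m-1$ signs.

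\smallskip
\emph{$P(a,1)$ implies $P(a+1,0)$ if $a<n$.} Here $\mathcal G$ is a single twisted bundle and $m\geq2a+2$. Put $b=2n-a>a$, and regard $x_m$ as the parameter $z$. By $P(a,1)$, we can choose $x_1,\dots,x_{m-1}$ so that $F=\mathcal G\otimes\bigotimes_{j<m}\U_{x_j}^{\varepsilon_j}$ satisfies
\[
H^i(Y,F\otimes\U_x^{\varepsilon_m})=0\qquad\text{for all }x\in X\text{ and }i\notin[a,b].
\]
So $K=\Phi_{\U^{\varepsilon_m}}(F)$ is locally a complex of vector bundles in degrees $a,\dots,b$. Its lowest cohomology sheaf $\cH^a$ is the kernel of a map of vector bundles, hence is reflexive.

Outside a finite subset of $X$, the dimensions of the groups above are constant and the sheaves $\cH^i$ commute with base change. On that open set, $\bar\sigma^{\,n-a}\colon\cH^a\to\cH^b$ is an isomorphism by Theorem~\ref{thm_lefschetz}. Since $\cH^a$ is reflexive, the inverse extends to a map $\nu\colon\cH^b\to\cH^a$ on $X$. Consider the composition with the truncation maps
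\[
K\longrightarrow\cH^b[-b]\xrightarrow{\ \nu\ }\cH^a[-b]\longrightarrow K[a-b].
\]
It induces $\nu$ on cohomology sheaves in degree $b$. But $\Hom(K,K[a-b])=\Ext^{a-b}(F,F)=0$, by full faithfulness. Hence $\nu=0$, and so $\cH^a=0$. Thus $H^i(Y,F\otimes\U_{x_m}^{\varepsilon_m})=0$ for $i\leq a$ and general $x_m$. By semicontinuity, $P(a+1,0)$ holds.
\end{proof}

\subsection{Stability of tensor products}

\begin{df}
Let $E$ be a twisted polystable bundle and $P$ a polystable bundle on a very general manifold. We say that $E$ \emph{avoids} $P$ if $\Hom(\cEnd_0(E),P)=0$.
\end{df}

\begin{rmk}\label{rmk_tensor}
A twisted polystable bundle is stable exactly when it avoids $\cO$. Suppose that $E_1$ is stable and avoids $P$, and that $E_2$ avoids $\cEnd(E_1)\otimes(P\oplus\cO)$. Then $E_1\otimes E_2$ is stable and avoids $P$. This follows from the decomposition
\[
\cEnd_0(E_1\otimes E_2)=\cEnd_0(E_1)\oplus\bigl(\cEnd(E_1)\otimes\cEnd_0(E_2)\bigr).
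\]
\end{rmk}

\begin{lem}\label{lem_avoid}
Let $Z,Z'$ be very general and let $\cK$ be a twisted bundle on $Z\times Z'$. Suppose that $\cK_z$ is stable for general $z\in Z$ and that $\cK^{z'}$ is simple for general $z'\in Z'$. Let $P$ be a polystable bundle on $Z'$. Then $\cK_z$ avoids $P$ for general $z$.
\end{lem}
\begin{proof}
We may assume that $P$ is stable and non-trivial. It suffices to show that $\Hom(\cK_z,\cK_z\otimes P)=0$ for general $z$.

The sheaf $p_{Z'*}\cEnd_0(\cK)$ is torsion-free of rank zero, so it vanishes. By the projection formula, $\cK\otimes P$ is therefore simple. Put
\[
N=p_{Z*}\cHom(\cK,\cK\otimes P),\qquad N'=p_{Z*}\cHom(\cK\otimes P,\cK).
\]
Let $Z^\circ\subset Z$ be the complement of a finite set, chosen so that on $Z^\circ$ the bundle $\cK_z$ is stable and $N,N'$ are locally free and commute with base change. Composition gives a pairing $N\otimes N'\to\cO_{Z^\circ}$. It is perfect, because $\cEnd(\cK_z)\otimes P$ is polystable. Hence the composition
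\[
e\colon\ \cK\otimes P\longrightarrow (N')^\vee\otimes\cK\simeq N\otimes\cK\longrightarrow\cK\otimes P
\]
is an idempotent on $Z^\circ\times Z'$, with image isomorphic to $N\otimes\cK$. By Hartogs' theorem $e$ extends to $Z\times Z'$, so $e=0$ or $e=1$.

If $e=1$, then $\cK_z\otimes P$ is a sum of copies of $\cK_z$, which forces $c_2(P)=0$. Then $P$ is flat, hence trivial, contrary to our assumption. So $e=0$ and $N$ vanishes on $Z^\circ$.
\end{proof}

Lemma~\ref{lem_avoid} applies to $\U$ and $\U^\vee$, with the two factors in either order. In particular, if $G$ is a stable twisted bundle on $Y$, then $G\otimes\U_{x_1}^{\varepsilon_1}\otimes\dots\otimes\U_{x_m}^{\varepsilon_m}$ is stable for general $\underline x\in X^m$. Indeed, Remark~\ref{rmk_tensor} gives one such $\underline x$, and simplicity is a Zariski open condition.

\subsection{Stability of Fourier--Mukai transforms}

\begin{thm}\label{thm_transform}
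Let $G$ be a stable bundle on $Y$ and let $P$ be a polystable bundle on $X$. There is a stable bundle $E$ on $X$ that avoids $P$ and whose Chern character is a non-zero multiple of
\[
\td_X^{-1}\cdot W_r\bigl(\ch(G)\td_Y^{-n-1}\bigr).
\]
\end{thm}
\begin{proof}
For general $\underline x\in X^{2n+2}$, the untwisted bundle
\[
F=G\otimes\bigotimes_{j=1}^{n+1}\bigl(\U_{x_{2j-1}}\otimes\U_{x_{2j}}^\vee\bigr)
\]
is stable. By Theorem~\ref{thm_vanishing} with $k=2$, we may also assume that
\[
H^i(Y,F\otimes\U_z^\vee\otimes\U_{z'})=0\qquad\text{for all }(z,z')\in X\times X\text{ and }i\neq n.
\]
The groups $H^n$ are then the fibres of a twisted bundle $\cK$ on $X\times X$, with
\[
\cK_z=\Phi_\U(F\otimes\U_z^\vee)[n],\qquad \cK^{z'}=\Phi_{\U^\vee}(F\otimes\U_{z'})[n].
\]
By full faithfulness, these bundles are non-zero and simple for general $z$ and $z'$.

Fix $z\in X$ and $y\in Y$. The bundle
\[
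\mathcal V=\U\otimes p_Y^*(F\otimes\U_z^\vee)\otimes p_X^*(\U^y)^\vee
\]
is untwisted, and $c_1(\mathcal V)=0$ since $\Pic(X\times Y)=0$. The bundle $\cEnd(\mathcal V)$ is a tensor product of bundles with unitary hyperholomorphic connections. So $\mathcal V$ is polystable by \cite[Corollary 3.8]{AB01}. Its Hermite--Einstein connection induces that of $\cEnd(\mathcal V)$, and is therefore hyperholomorphic. By Theorem~\ref{thm_nahm}, the untwisted bundle
\[
E=R^np_{X*}\mathcal V=\cK_z\otimes(\U^y)^\vee
\]
is polystable. As $\cEnd(\cK_z)$ is a direct summand of $\cEnd(E)$, the twisted bundle $\cK_z$ is polystable too.

Now Lemma~\ref{lem_avoid} applies to $\cK$, so we can choose $z$ such that $\cK_z$ is stable and avoids $P$. By the same lemma for $\U^\vee$ and by Remark~\ref{rmk_tensor}, the bundle $E$ is stable and avoids $P$ for general $y$. Finally, Grothendieck--Riemann--Roch gives
\[
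\ch(E)=(-1)^n\,\kappa((\U^y)^\vee)\,\td_X^{-1/2}\cdot W_r\bigl(\kappa(F\otimes\U_z^\vee)\td_Y^{1/2}\bigr),
\]
and the formula follows from \eqref{eq_fibres}.
\end{proof}

\section{The semigroup of logarithmic Chern characters}\label{sec_semigroup}

We now translate Section~\ref{sec_vanishing} into statements about subsets of $\sH^+$, the ideal of classes of positive degree in $\sH$.

\subsection{Sums and inversions}

\begin{df}
Let $Y$ be very general. Let $\cT\subset\sH^+$ be the set of classes $\ell(E)$ of stable bundles on $Y$. Let $\cS\subset\cT$ be the set of classes $x$ such that, for every polystable bundle $P$, some stable bundle $E$ with $\ell(E)=x$ avoids $P$.
\end{df}

By Lemma~\ref{lem_transport}, both sets are preserved by all parallel transport operators, so they do not depend on $Y$. By the same lemma, $\sR(Y')$ is identified with the span $\sR$ of $\exp(\cT)$, for every IHS manifold $Y'$.

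Let $D\subset\sH^+$ be the Zariski open set where $\int e^{x+(n+1)u}\neq0$. For $x\in D$ and $r\geq 2$ define
\begin{equation}\label{eq_inversion}
\iota_r(x)=\log\frac{w_r\bigl(e^{x+(n+1)u}\bigr)}{\int e^{x+(n+1)u}},\qquad f_r(x)=u+\delta_{1/r}\,\iota_r(x).
\end{equation}
The fraction has constant term $1$, because $w_r$ reverses degrees and $w_r(\pt)=1$. By Theorem~\ref{thm_kernel}(4), there are only finitely many distinct maps $\iota_r$.

The class $e^{f_r(x)-u}$ is proportional to $W_r(e^{x+(n+1)u})$. So $f_r$ is an isomorphism, defined over $\QQ$, from $D$ onto the open set $D'\subset \sH^+$ where $Q(z)=\int e^{z-u}$ does not vanish. Moreover,
\begin{equation}\label{eq_Q}
Q(f_r(x))\cdot\int e^{x+(n+1)u}\quad\text{is a non-zero constant.}
\end{equation}

\begin{prop}\label{prop_operations}
We have $u\in\cS$, $\cS+\cS\subset\cS$ and $\cT+\cS\subset\cT$. Moreover $\cT\subset D$, and $f_r(\cT)\subset\cS$ for every $r\geq2$.
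\end{prop}
\begin{proof}
The two inclusions for sums follow from Remark~\ref{rmk_tensor}. The same remark, Lemma~\ref{lem_avoid} and \eqref{eq_fibres} show that the bundles $\U_x\otimes\U_{x'}^\vee$ place $u$ in $\cS$. The last assertion restates Theorem~\ref{thm_transform}; note that $\ell(G)\in D$ because $E$ has non-zero rank.
\end{proof}

\subsection{The algebra spanned by Chern characters}
Let $V\subset\sH^+$ be the $\QQ$-span of $\cS$. Being a semigroup, $\cS$ is Zariski dense in $V$.

\begin{prop}\label{prop_algebra}
The space $V$ is graded and contains $\cT$, and each $\iota_r$ restricts to a birational self-map of $V$. Moreover $\sR=\QQ\oplus V$, and this is a subalgebra of $\sH$ containing the Chern classes.
\end{prop}
\begin{proof}
By density, $f_r(V\cap D)\subset V\cap D'$. Both sides are irreducible closed subsets of $D'$ of the same dimension, so they are equal. Since $f_r$ is injective and $f_r(\cT)\subset V$, we get $\cT\subset V$.

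As $u\in V$, the map $\iota_r$ sends $V$ birationally onto $\delta_rV$. Choose $r\neq s$ with $\iota_r=\iota_s$. Then $\delta_{r/s}V=V$, so $V$ is graded. In particular, $V$ contains the homogeneous components of
\[
u=\sum_{j\geq1}\frac{B_{2j}}{2j}\ch_{2j}(T_Y),
\]
where the $B_{2j}\neq0$ are the Bernoulli numbers. By \cite{OSV22},
\[
\int_Y\ch_{2n}(T_Y)=(-1)^n\frac{(2n+2)!}{(n!)^4(2n-1)}\neq0 .
\]
Hence $\pt\in V$.

Let $Z\subset\sH_\CC$ be the Zariski closure of $\CC^*\cdot\exp(V_\CC)$. It has dimension $\dim V+1$ and is closed under multiplication. It is preserved by $w_r$, because $\iota_r$ preserves $V$. The identity $e^{x+t\,\pt}=e^x+t\,\pt$ shows that $Z+\CC\,\pt=Z$. Applying $w_r$, we get $Z+\CC\cdot1=Z$. Multiplying by $e^x$, we get $Z+\CC e^x=Z$ for every $x\in V_\CC$.

Therefore $Z$ is the linear span of $\exp(V_\CC)$, which is $\sR_\CC$ because $\cT$ is dense in $V$. Being linear, $Z$ equals its tangent space at $1$, which is $\CC\oplus V_\CC$.
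\end{proof}

\begin{lem}\label{lem_q}
The class $q^\vee$ belongs to $V$.
\end{lem}
\begin{proof}
Take $(X,Y,\U)$ as in Theorem~\ref{thm_kernel} and put $\mathcal A=\cEnd(\U)$. Let $G$ be a stable bundle on $Y$ and let $j\geq0$. Tensor $\mathcal A^{\otimes j}\otimes p_Y^*G$ with $n+1$ general bundles of the form $\U_x\otimes\U_{x'}^\vee$. By Theorem~\ref{thm_vanishing} with $k=1$ and Theorem~\ref{thm_nahm}, the derived direct image on $X$ is a shifted polystable bundle. Hence
\[
p_{X*}\bigl(\ch(\mathcal A)^j\ch(G)\td_Y^{-n}\bigr)\in\sR(X).
\]
The classes $\ch(G)\td_Y^{-n}$ span $\sR(Y)$, so $p_{X*}\bigl((\ch(\mathcal A)-\rk\mathcal A)^2\gamma\bigr)\in\sR(X)$ for all $\gamma\in\sR(Y)$. Let $\gamma$ be the component of $\td_Y$ in $H^{4n-4}$. Taking the part of degree $4$, we obtain $p_{X*}(\ch_2(\mathcal A)^2\gamma)\in\sR(X)$.

By \eqref{eq_fibres}, we have $\ch_2(\mathcal A)=c\,(c_2(X)+c_2(Y))+\psi$, with $c\in\QQ$ and $\psi\in H^2(X)\otimes H^2(Y)$. The class $p_{X*}(\ch_2(\mathcal A)^2\gamma)$ differs from $p_{X*}(\psi^2\gamma)$ by a multiple of $c_2(X)$, so $p_{X*}(\psi^2\gamma)\in\sR(X)$.

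The tensor $\psi$ is non-degenerate by Theorem~\ref{thm_kernel}(2). The form $\lambda\mapsto\int_Y\gamma\lambda^2$ is a non-zero multiple of $q_Y$, by the Riemann--Roch formula $\int_Ye^\lambda\td_Y=\binom{q_Y(\lambda)/2+n+1}{n}$ of \cite{EGL01}. So $p_{X*}(\psi^2\gamma)$ is a non-zero element of $\Sym^2H^2(X,\QQ)\cap\sH(X)=\QQ\, q_X^\vee$.
\end{proof}

This proves part (1) of Theorem~\ref{thm_main}, with $\sR^+=V$.

\section{Stable bundles with prescribed Chern character}\label{sec_existence}

In this section we show that $\cS$ contains every rational point that lies deep enough in a cone. We use a Euclidean norm on $V_\RR$ for which the graded pieces are orthogonal.

\subsection{Classes with small denominator}

\begin{lem}\label{lem_digits}
There are a graded lattice $\Gamma\subset V$, contained in the group generated by $\cS$, and a constant $A$ with the following property. For every integer $M\geq1$ and every $x\in\frac1M\Gamma$, there is $s\in\cS$ with $x-s\in\Gamma$ and $\|s\|\leq A\log(2M)$.
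\end{lem}
\begin{proof}
Each of the finitely many sets $\iota_r(\cS)$ is Zariski dense in $V$, so the differences of its elements span $V$. Choose a graded lattice $\Gamma$ that lies in the group generated by $\cS$ and, for every $r$, in the group generated by these differences. Let $e_i\in H^{2j_i}$ be a homogeneous basis of $\Gamma$, and for $I\geq 1$ put
\[
\Pi_I=\Bigl\{\sum b_ie_i\ \Big|\ b_i\in\ZZ,\ 0\leq b_i<2^{Ij_i}\Bigr\}=\Pi_1+\delta_2\Pi_1+\dots+\delta_{2^{I-1}}\Pi_1 .
\]

Fix one of the maps $\iota_r$. Write each $b\in \Pi_1$ as $b^+-b^-$, where $b^+$ and $b^-$ are sums of the same number $k_b\geq 1$ of elements of $\iota_r(\cS)$. Put $z_r=\sum_bb^-$ and $k=\sum_bk_b$. Every element of $z_r+\Pi_1$, including $z_r$ itself, is then a sum of exactly $k$ elements of $\iota_r(\cS)$. This remains true when $(z_r,k)$ is multiplied by a positive integer. So we may assume that $k$ is independent of $r$, that $ku\in\Gamma$, and that the $z_r$ lie in a finite subset of $\Gamma$. By \eqref{eq_inversion} and Proposition~\ref{prop_operations},
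\begin{equation}\label{eq_digits}
ku+\delta_{1/r}(z_r+\Pi_1)\subset\cS\qquad\text{for all }r\geq2.
\end{equation}

Let $I\geq1$ be minimal with $2^I\geq M$. For $N\in\{1,M\}$, consider the sumset
\[
\Sigma(N)=\sum_{i=1}^I\delta_{1/(2^iN)}\bigl(z_{2^iN}+\Pi_1\bigr).
\]
By \eqref{eq_digits}, we have $kIu+\Sigma(N)\subset\cS$. Since $\|\delta_{1/r}z\|\leq\|z\|/r$, the set $\Sigma(N)$ is bounded independently of $I$ and $N$. Moreover $\Sigma(N)=\delta_{1/(2^IN)}(z+\Pi_I)$ for some $z\in\Gamma$.

The set $\Pi_I$ surjects onto $\Gamma/\delta_M\Gamma$ and onto $\Gamma/\delta_{2^I}\Gamma$. Therefore $\Sigma(M)$ surjects onto $\delta_{1/(2^IM)}\Gamma\,/\,\delta_{1/2^I}\Gamma$, and $\Sigma(1)$ surjects onto $\delta_{1/2^I}\Gamma\,/\,\Gamma$. As $x\in\delta_{1/(2^IM)}\Gamma$, there are $p\in\Sigma(M)$ and $p'\in\Sigma(1)$ with $x-p-p'\in\Gamma$. The class $s=2kIu+p+p'$ has the required properties.
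\end{proof}

Let $s_1,\dots,s_m\in\cS$ be any elements generating a group that contains $\Gamma$, and let $\cC_0\subset V_\RR$ be the closed convex cone that they span. The \emph{depth} $\dep(x)$ of $x\in V_\RR$ is its distance from the complement of $\cC_0$. This function is $1$-Lipschitz and positively homogeneous.

\begin{lem}\label{lem_log}
There is a constant $A'$ such that every $x\in\frac1M\Gamma$ with $\dep(x)\geq A'\log(2M)$ lies in $\cS$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem_digits}, it suffices to show that points of $\Gamma$ of large depth lie in $\cS$. This is a standard property of finitely generated semigroups. Indeed, given $T$, any $x\in\Gamma$ of large enough depth can be written as $\sum t_is_i$ with all $t_i\geq T$. The element $x-\sum\lfloor t_i\rfloor s_i$ lies in a finite subset, independent of $T$, of the group generated by the $s_i$. So it is an integer combination of the $s_i$ with bounded coefficients. If $T$ is large, $x$ is then a combination of the $s_i$ with positive integer coefficients.
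\end{proof}

\subsection{Classes with arbitrary denominator}

\begin{thm}\label{thm_deep}
There is a constant $R_0$ such that every $x\in V$ with $\dep(x)\geq R_0$ lies in $\cS$.
\end{thm}
\begin{proof}
Let $f=f_2$. Its inverse $g\colon V\cap D'\to V\cap D$ is a polynomial map divided by a power of $Q$.

\smallskip
\emph{Step 1: the map $f$ sends some very deep points to a bounded set.} By Lemma~\ref{lem_q}, the polynomial $y\mapsto\int y^n$ does not vanish identically on $V$. Choose $y\in V$ with $\dep(y)\geq2$ and $\int y^n\neq0$. Since $y$ has no component in $H^2$, the class $e^{ty+(n+1)u}$ is a polynomial of degree at most $n$ in $t$, and its integral has degree exactly $n$. Hence the points $z_t=f(ty)$ are defined and bounded for large $t$. By \eqref{eq_Q}, the number $|Q(z_t)|$ is comparable to $t^{-n}$.

It follows that, on the ball of radius $t^{-n-1}$ about $z_t$, the derivative of $g$ is bounded by a fixed power of $t$. So there is an integer $c>n$ such that, for all large $t$,
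\begin{equation}\label{eq_ball}
\|z-z_t\|\leq t^{-c}\quad\Longrightarrow\quad z\in D'\ \text{ and }\ \|g(z)-ty\|\leq1 .
\end{equation}
In that case $\dep(g(z))\geq2t-1\geq t$.

\smallskip
\emph{Step 2: squaring the depth.} Let $R$ be a large integer, and let $x\in V$ have $\dep(x)\geq R$. Put $t=R^2$ and $M=t^{c+1}$. Choose $s\in\frac1M\Gamma$ with $\|x-s-z_t\|\leq t^{-c}$. Since $z_t$ is bounded, we have
\[
\dep(s)\geq R-O(1)\geq A'\log(2M),
\]
so $s\in\cS$ by Lemma~\ref{lem_log}. By \eqref{eq_ball}, the class $x'=g(x-s)\in V$ satisfies
\[
x=s+f(x'),\qquad\dep(x')\geq R^2.
\]
By Proposition~\ref{prop_operations}, if $x'\in\cS$ then $x\in\cS$. All of this holds for $R\geq R_0$, where the integer $R_0\geq2$ does not depend on $x$.

Let $h(x)$ be the logarithm of the least positive integer $N$ with $Nx\in\Gamma$. The point $x-s$ lies in a fixed bounded set, and $h(x-s)\leq h(x)+\log M$. Since $g$ is a fixed rational map defined over $\QQ$, there is a constant $B$, independent of $x$ and $R$, such that
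\begin{equation}\label{eq_height}
h(x')\leq B\bigl(h(x)+\log R\bigr).
\end{equation}

\smallskip
\emph{Step 3: termination.} Start from $x_0\in V$ with $\dep(x_0)\geq R_0$. Iterating Step 2 gives classes $x_i$ with $\dep(x_i)\geq R_i=R_0^{2^i}$. By \eqref{eq_height}, the sequence $h(x_i)$ grows at most exponentially in $i$, whereas $R_i$ grows doubly exponentially. For large $i$ we thus have $\dep(x_i)\geq A'(h(x_i)+\log2)$, and $x_i\in\cS$ by Lemma~\ref{lem_log}. It follows that $x_{i-1},\dots,x_0$ all lie in $\cS$.
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Part (1) was proved in Section~\ref{sec_semigroup}. Let $\cC$ be the interior of the convex cone generated by $\cS$. It is non-empty because $\cS$ spans $V$, and its closure contains $u=-\log\td_Y$.

Let $\cC'\subset\cC\cup\{0\}$ be a closed cone. By compactness, we can choose $s_1,\dots,s_m$ as above so that $\cC'\setminus\{0\}$ lies in the interior of $\cC_0$. Then $\dep(x)/\|x\|$ is bounded below on $\cC'\setminus\{0\}$ by a positive constant. By Theorem~\ref{thm_deep}, there is $\epsilon>0$ such that, for every rational $x\in\cC'$ with $\|x\|\geq1/\epsilon$, the class $x-ku$ lies in $\cS$, where $k=\lceil\epsilon\|x\|\rceil$.

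Work first on a very general manifold carrying a kernel $\U$. Choose a stable bundle $G$ with $\ell(G)=x-ku$. For general $\underline x\in X^{2k}$, the bundle
\[
E=G\otimes\bigotimes_{j=1}^k\bigl(\U_{x_{2j-1}}\otimes\U_{x_{2j}}^\vee\bigr)
\]
is stable, and $\ell(E)=x$. The fibres of $\U$ are pairwise non-isomorphic (see Appendix~\ref{app}), so the Kodaira--Spencer maps $T_{x_j}X\to H^1(\cEnd_0(\U_{x_j}))$ are injective at general points. The sum of their targets is a direct summand of $H^1(\cEnd(E))$. Hence the moduli space has dimension at least $4nk\geq\epsilon\|x\|$ at $[E]$.

Lemma~\ref{lem_transport} carries $E$ to an $\omega$-stable bundle on $Y$ with the same properties. This bundle is modular by Fujiki's relation, since its discriminant lies in $\sH(Y)$. Finally, on a projective IHS manifold, a sheaf that is stable for a K\"ahler class is stable for some ample class \cite[Lemma B.2]{BBMVZ}.
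\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_disc}]
Choose a rational class $y\in\cC$ and put $\theta=e^y$. For (1), apply Theorem~\ref{thm_main} to $x=\log\gamma+ty$. For (2), note that $d(E)/\rk(E)^2$ is a non-zero rational linear function of $\ell(E)$. It is non-negative on $\cS$ by the Bogomolov inequality, hence positive on the open cone $\cC$. Now apply Theorem~\ref{thm_main} to the rational multiples of $y$.
\end{proof}

\section{An explicit region for fourfolds}\label{sec_examples}

Let $n=2$ and let $Y$ be very general. Write classes of $\sH^+$ as $x=-a(x)\,c_2+b(x)\,c_2^2$, where $c_i=c_i(Y)$. Recall that $\int c_2^2=828$ and $\int c_4=324$. Corollary~\ref{cor_fourfolds} concerns the classes with $b=(\tau-\frac12)a^2$. To reach them, we add to the region given by Theorem~\ref{thm_deep} the classes of bundles associated with large representations.

\subsection{Associated bundles}
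Let $E$ be a stable bundle of rank at least two. Its holonomy group $L$ is compact, connected and semisimple, since $Y$ is simply connected and $L$ acts irreducibly with determinant one. Each dominant weight $\lambda$ of $L$ gives a stable bundle $E_\lambda$. In Kirillov's form, the Weyl character formula reads
\[
\frac{\chi_\lambda(e^\xi)}{\chi_\lambda(1)}=\frac{m_{\lambda+\rho}(\xi)}{m_\rho(\xi)},\qquad m_\mu(\xi)=\int_Le^{\langle g\mu,\xi\rangle}dg .
\]
Hence $a_j=a(\ell(E_{j\lambda}))$ and $b_j=b(\ell(E_{j\lambda}))$ are polynomials in $j$, of degree at most $2$ and $4$ respectively.

\begin{lem}\label{lem_negative}
For a suitable $\lambda$, the coefficient of $j^4$ in $b_j$ is negative.
\end{lem}
\begin{proof}
This coefficient, multiplied by $c_2^2$, is the characteristic class of the invariant polynomial
\[
p_\lambda(\xi)=\frac1{24}\int_L\langle g\lambda,\xi\rangle^4dg-\frac18\Bigl(\int_L\langle g\lambda,\xi\rangle^2dg\Bigr)^2.
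\]
Fix a simple factor of the Lie algebra of $L$, of dimension $N$, and let $\xi_1$ be the component of $\xi$ in it. For $\lambda$ in the unit sphere of the dual of this factor, the second integral equals $|\xi_1|^2/N$. The average of $p_\lambda$ over that sphere is therefore
\[
\frac18\Bigl(\frac1{N(N+2)}-\frac1{N^2}\Bigr)|\xi_1|^4 .
\]
The characteristic class of $|\xi_1|^2$ is a non-zero real multiple of $c_2$, because the adjoint bundle of the simple factor is not flat. So the coefficient is negative on a non-empty open invariant cone, and this cone contains a dominant weight.
\end{proof}

For $E=T_Y$, whose holonomy group is $Sp(2)$, we use two explicit sequences. They are $\Sym^jT_Y$ and the traceless part of $\Sym^j(\Lambda^2_0T_Y)$, where $\Lambda^2_0T_Y$ is the rank $5$ summand of $\Lambda^2T_Y$.

\begin{lem}\label{lem_tangent}
In both cases $a_j$ has degree $2$. The ratio $\frac12+b_j/a_j^2$ tends to $\frac{20}{69}$ for the first sequence and to $\frac{25}{46}$ for the second.
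\end{lem}
\begin{proof}
Let $\pm v,\pm v'$ be the Chern roots of $T_Y$. The generating series of the Chern characters are $\prod_i(1-te^{\xi_i})^{-1}$ and $(1+t)\prod_i(1-te^{\xi_i})^{-1}$. Here $\xi_1,\dots,\xi_4$ are $\pm v,\pm v'$ in the first case and $\pm v\pm v'$ in the second. Expanding at $t=1$ gives
\[
\frac{\ch_k}{\rk}=\frac{3!}{(k+3)!}\,h_k\,j^k+O(j^{k-1}),
\]
where $h_k$ is the complete symmetric polynomial of degree $k$ in the $\xi_i$. So the limit is $\frac{10}{21}\int h_4\big/\int h_2^2$. In the first case $h_2=-c_2$ and $h_4=c_2^2-c_4$, which gives $\frac{10}{21}\cdot\frac{504}{828}=\frac{20}{69}$. In the second case $h_2=-2c_2$ and $h_4=3c_2^2+4c_4$, which gives $\frac{10}{21}\cdot\frac{3780}{3312}=\frac{25}{46}$.
\end{proof}

\subsection{Filling the region}

\begin{proof}[Proof of Corollary~\ref{cor_fourfolds}]
By Lemma~\ref{lem_transport}, we may assume that $Y$ is very general. Since $u\in\cS$, there are non-trivial stable bundles $E',E''$ such that $E'$ avoids $\cEnd(T_Y)$ and $E''$ avoids $\cEnd(T_Y)\oplus\cEnd(E')$. A simple factor of the holonomy algebra of $T_Y\oplus E'\oplus E''$ acts non-trivially on only one summand. Otherwise its adjoint bundle would occur in two of the three bundles of traceless endomorphisms. So the holonomy group is the product of the three holonomy groups, and every bundle $(T_Y)_\lambda\otimes E'_{\lambda'}\otimes E''_{\lambda''}$ is stable.

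Choose $y\in\cC$ with $a(y)=1$, and consider the linear form $\tilde b=b-b(y)a$, which vanishes at $y$. By Theorem~\ref{thm_deep}, there is $\eta>0$ such that
\begin{equation}\label{eq_narrow}
z\in V,\quad a(z)\geq1/\eta,\quad|\tilde b(z)|\leq\eta\,a(z)\qquad\Longrightarrow\qquad z\in\cS .
\end{equation}
Along the two sequences of Lemma~\ref{lem_tangent}, the form $\tilde b$ is a quartic polynomial in $j$, with negative and positive leading coefficient respectively. Along the sequences that Lemma~\ref{lem_negative} gives for $E'$ and $E''$, it is a quartic polynomial with negative leading coefficient. All four polynomials vanish at $j=0$. Near a value of large size $T$, their consecutive values differ by $O(T^{3/4})$.

Let $x=-a\,c_2+(\tau-\frac12)a^2c_2^2$, with $a$ large. Choose the class $x_0$ of a member of one of the two sequences of Lemma~\ref{lem_tangent} such that
\[
0\geq\tilde b(x-x_0)=O(a^{3/2}).
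\]
Since $\tau$ lies strictly between the two limits in that lemma, we have $a(x_0)\leq(1-\eta')a$ for some $\eta'>0$ depending only on $\tau$. Next choose classes $x_1$ and $x_2$ in the sequences of $E'$ and $E''$ such that
\[
0\geq\tilde b(x-x_0-x_1)=O(a^{9/8}),\qquad\tilde b(x-x_0-x_1-x_2)=O(a^{27/32}).
\]
Then $a(x_1)+a(x_2)=O(a^{3/4})$. For large $a$, the class $z=x-x_0-x_1-x_2$ therefore satisfies \eqref{eq_narrow}. Since $x_0+x_1+x_2\in\cT$, we conclude that $x\in\cT+\cS\subset\cT$.
\end{proof}

\appendix

\section{Complements on Markman's kernels}\label{app}

We prove parts (3) and (4) of Theorem~\ref{thm_kernel}. For projective $X$ and $Y$, the statement about the functors in (3) is due to Kapustka and Kapustka \cite[Theorem 2.3]{KK23}. Part (4) is closely related to Markman's study of normalised transforms in \cite[Section 10]{Mar24a}; see also \cite[Section 1]{MSY26}.

\begin{proof}[Proof of Theorem~\ref{thm_kernel}(3)]
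The connection on $\cEnd(\U)$ restricts to a hyperholomorphic connection on each fibre, so the fibres of $\U$ are polystable \cite[Lemma A.1]{BBMVZ}. Since $\U^{[n]}$ is the kernel of an equivalence, its fibres in either direction are simple and mutually orthogonal. The dimensions of the $\Ext$ groups between fibres are constant along twistor lines, by \cite[Corollary 8.1]{Ver96a} and the proof of \cite[Theorem 2.3]{KK23}. So the fibres of $\U$ are simple and mutually orthogonal too.

Let $\mathcal Q$ be the relative $R\cHom$ complex on $Y\times Y$ whose derived fibre at $(y,y')$ is $R\!\Hom(\U^y,\U^{y'})$. Both functors are fully faithful once we know that the trace map $\mathcal Q\to\cO_\Delta[-2n]$ is an isomorphism. This can be checked on the slices $\{y\}\times Y$.

On such a slice, $\mathcal Q$ is locally a complex of vector bundles in degrees $0,\dots,2n$, and it is exact away from $y$. By the acyclicity lemma, it is a sheaf of finite length placed in degree $2n$. The trace maps this sheaf onto $\CC_y$. After tensoring with $\U_x^\vee$ to remove the twist, its length is computed by Riemann--Roch. So the length is the same as for $\U^{[n]}$, namely $1$.
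\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_kernel}(4)]
The map $W_r$ sends $\sH(Y)$ to $\sH(X)$, because it preserves Hodge classes. Fix a projective $K3$ surface $S_0$. Let $\mathsf G$ be the connected complex algebraic group acting on $H^*(S_0^{[n]},\CC)$ whose Lie algebra is the LLV algebra.

Markman \cite[Section 7]{Mar24a} shows that conjugation by the Bridgeland--King--Reid equivalence defines a functor $\Theta_n$ on cohomological correspondences. In particular, it gives a representation on $H^*(S_0^{[n]},\QQ)$ of the group $\mathsf O$ of isometries of the integral Mukai lattice of $S_0$ that are compositions of derived equivalences and parallel transport operators. The image of $\mathsf O$ normalises $\mathsf G$, by \cite{Tae23}. For $\lambda\in H^2(S_0,\ZZ)$, the operator $\Theta_n(e^\lambda)$ is the cup product with $e^\lambda$, which lies in $\mathsf G$. The conjugates of the isometries $e^\lambda$ generate a subgroup of finite index in $\mathsf O$ \cite[Section 3]{GHS09}. Hence $\Theta_n(\mathsf O)$ meets only finitely many cosets of $\mathsf G$.

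Transport $H^*(X)$ and $H^*(Y)$ back to $M^{[n]}$ and $S^{[n]}$ along the twistor path, and then to $S_0^{[n]}$ through deformations of $K3$ surfaces. This identifies $W_r$ with $e^{\lambda}\,\Theta_n(\phi_r)\,e^{\lambda'}$, where $\phi_r\in\mathsf O$ and $\lambda,\lambda'\in H^2(S_0^{[n]},\QQ)$. So the $W_r$ lie in finitely many cosets of $\mathsf G$.

Suppose that $W_rW_s^{-1}\in\mathsf G$. This element preserves degrees. The centraliser of the grading torus in $\mathsf G$ is connected, and its Lie algebra is spanned by the grading operator and $\mathfrak{so}(H^2)$. Hence $W_rW_s^{-1}$ acts on $\sH_\CC$ as $t^{-n}\delta_t$ for some $t\in\CC^*$. Since $W_r(\pt)=n!r^n$, we have $t^{-n}=(r/s)^n$. Therefore $w_rw_s^{-1}=\delta_{rt/s}$, where $rt/s$ is an $n$-th root of unity. Each coset thus contributes at most $n$ maps $w_r$.
\end{proof}

\begin{thebibliography}{BBMVZ}
\bibitem[AB01]{AB01} B.~Anchouche, I.~Biswas, \emph{Einstein--Hermitian connections on polystable principal bundles over a compact K\"ahler manifold}, Amer. J. Math. 123 (2001).
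\bibitem[BJ03]{BJ03} C.~Bartocci, M.~Jardim, \emph{Hyperk\"ahler Nahm transform}, arXiv:math/0312045.
\bibitem[BBMVZ]{BBMVZ} N.~Bignami, L.~Buelli, I.~Mac\'ias Tarr\'io, R.~Vacca, V.~Zuliani, \emph{On moduli spaces of vector bundles on $K3^{[n]}$-type IHS manifolds}, arXiv:2606.23622.
\bibitem[Bot24]{Bot24} A.~Bottini, \emph{O'Grady's tenfolds from stable bundles on hyper-K\"ahler fourfolds}, preprint (2024).
\bibitem[DFO25]{DFO25} A.~D'Andrea, E.~Fatighenti, C.~Onorati, \emph{Higher discriminants of vector bundles and Schur functors}, arXiv:2503.15365.
\bibitem[EGL01]{EGL01} G.~Ellingsrud, L.~G\"ottsche, M.~Lehn, \emph{On the cobordism class of the Hilbert scheme of a surface}, J. Algebraic Geom. 10 (2001).
\bibitem[Fat23]{Fat23} E.~Fatighenti, \emph{Examples of non-rigid, modular vector bundles on hyperk\"ahler manifolds}, arXiv:2302.09025.
\bibitem[FO24]{FO24} E.~Fatighenti, C.~Onorati, \emph{Modular vector bundles with and without moduli}, arXiv:2409.12821.
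\bibitem[FT25]{FT25} A.~Frassineti, F.~Tufo, \emph{Modular vector bundles on hyperk\"ahler manifolds of Debarre--Voisin type}, arXiv:2502.18360.
\bibitem[GHS09]{GHS09} V.~Gritsenko, K.~Hulek, G.~K.~Sankaran, \emph{Abelianisation of orthogonal groups and the fundamental group of modular varieties}, J. Algebra 322 (2009).
\bibitem[KK23]{KK23} G.~Kapustka, M.~Kapustka, \emph{Constructions of derived equivalent hyper-K\"ahler fourfolds}, arXiv:2312.14543.
\bibitem[KW15]{KW15} T.~Kr\"amer, R.~Weissauer, \emph{Vanishing theorems for constructible sheaves on abelian varieties}, J. Algebraic Geom. 24 (2015).
\bibitem[Mar10]{Mar10} E.~Markman, \emph{Integral constraints on the monodromy group of the hyperk\"ahler resolution of a symmetric product of a $K3$ surface}, Internat. J. Math. 21 (2010).
\bibitem[Mar24a]{Mar24a} E.~Markman, \emph{Rational Hodge isometries of hyper-K\"ahler varieties of $K3^{[n]}$-type are algebraic}, Compos. Math. 160 (2024); arXiv:2204.00516.
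\bibitem[Mar24b]{Mar24b} E.~Markman, \emph{Stable vector bundles on a hyper-K\"ahler manifold with a rank $1$ obstruction map are modular}, Kyoto J. Math. 64 (2024).
\bibitem[Maru78]{Mar78} M.~Maruyama, \emph{Moduli of stable sheaves II}, J. Math. Kyoto Univ. 18 (1978).
\bibitem[MSY26]{MSY26} D.~Maulik, J.~Shen, Q.~Yin, \emph{On the Orlov conjecture for hyper-K\"ahler varieties via hyperholomorphic bundles}, arXiv:2601.20289.
\bibitem[Muk87]{Muk87} S.~Mukai, \emph{On the moduli space of bundles on $K3$ surfaces I}, in: Vector bundles on algebraic varieties, Tata Inst. Fund. Res. (1987).
\bibitem[OSV22]{OSV22} G.~Oberdieck, J.~Song, C.~Voisin, \emph{Hilbert schemes of $K3$ surfaces, generalized Kummer, and cobordism classes of hyper-K\"ahler manifolds}, Pure Appl. Math. Q. 18 (2022).
\bibitem[OG22]{OG22} K.~G.~O'Grady, \emph{Modular sheaves on hyperk\"ahler varieties}, Algebr. Geom. 9 (2022).
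\bibitem[OG24]{OG24} K.~G.~O'Grady, \emph{Rigid stable vector bundles on hyperk\"ahler varieties of type $K3^{[n]}$}, arXiv:2211.08970.
\bibitem[OG26]{OG26} K.~G.~O'Grady, \emph{HK manifolds of Type $K3^{[a^2+1]}$ as moduli spaces of projective bundles on HK manifolds of Type $K3^{[2]}$}, arXiv:2606.03775.
\bibitem[Tae23]{Tae23} L.~Taelman, \emph{Derived equivalences of hyperk\"ahler varieties}, Geom. Topol. 27 (2023).
\bibitem[Tau84]{Tau84} C.~H.~Taubes, \emph{Self-dual connections on $4$-manifolds with indefinite intersection matrix}, J. Differential Geom. 19 (1984).
\bibitem[Ver96a]{Ver96a} M.~Verbitsky, \emph{Hyperholomorphic bundles over a hyperk\"ahler manifold}, J. Algebraic Geom. 5 (1996); arXiv:alg-geom/9307008.
\bibitem[Ver96b]{Ver96b} M.~Verbitsky, \emph{Cohomology of compact hyperk\"ahler manifolds and its applications}, Geom. Funct. Anal. 6 (1996).
\bibitem[Ver98]{Ver98} M.~Verbitsky, \emph{Trianalytic subvarieties of the Hilbert scheme of points on a $K3$ surface}, Geom. Funct. Anal. 8 (1998).
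\bibitem[Ver01]{Ver01} M.~Verbitsky, \emph{Hyperholomorphic connections on coherent sheaves and stability}, arXiv:math/0107182.
\bibitem[Yos01]{Yos01} K.~Yoshioka, \emph{Moduli spaces of stable sheaves on abelian surfaces}, Math. Ann. 321 (2001).
\end{thebibliography}

\end{document}
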